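\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.8cm,top=3.0cm,bottom=3.0cm,right=2.8cm]{geometry}

\newcommand{\eee}{{\rm e}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\dint}{\textup{d}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Volume ratio and Euclidean sections under cotype 2]{Optimal volume ratio and Euclidean sections\\ of spaces of cotype 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Asymptotic geometric analysis, cotype, Euclidean sections, Gaussian measure, Ka\v{s}in decomposition, Schatten classes, volume ratio}
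\subjclass[2020]{Primary: 46B07. Secondary: 46B06, 46B09, 47B10, 52A21, 52A23.}

\begin{abstract}
By theorems of Bourgain and Milman and of Milman and Pisier, a finite-dimensional normed space with cotype $2$ constant $q$ has volume ratio at most $Cq\log(2q)$. We determine the optimal bound: up to absolute constants, the largest volume ratio of an $n$-dimensional space with cotype $2$ constant at most $q$ is
$$
\min\big\{q\sqrt{\log(2q)},\,\sqrt n\big\}.
$$
In particular, the linear relation between the two parameters that holds for the Schatten classes fails in general. We also show that an $n$-dimensional space all of whose subspaces have volume ratio at most $\Lambda$ has, for every $k$, subspaces of codimension $k$ at Banach--Mazur distance at most $C\Lambda\sqrt{(n/k)\log(\eee n/k)}$ from Euclidean space. This extends the sharp Garnaev--Gluskin estimate from $\ell_1^n$ to all spaces of cotype $2$, and even of weak cotype $2$.
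\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The volume ratio of an $n$-dimensional real normed space $X$ with unit ball $K$ is
$$
\vr(X)=\left(\frac{\vol_n(K)}{\vol_n(\cE_X)}\right)^{1/n},
$$
where $\cE_X$ is the John ellipsoid, that is, the ellipsoid of largest volume inside $K$. This invariant grew out of Szarek's proof \cite{Sz} of Ka\v{s}in's theorem \cite{Ka} on nearly Euclidean decompositions of $\ell_1^n$, and the Schatten classes $\mathcal S_p^n$ were among its first test cases. Tomczak-Jaegermann \cite{TJ} had shown that the trace class has cotype $2$, and Szarek and Tomczak-Jaegermann \cite{ST} proved that $\vr(\mathcal S_1^n)$ is bounded. Following work of Saint Raymond \cite{SR}, the exact asymptotics of $\vr(\mathcal S_p^n)$ for all $1\le p\le\infty$ were found by Kabluchko, Prochno and Th\"ale \cite{KPT}. The volume ratio stays bounded for $p\le2$ and has order $n^{1/2-1/p}$ for $p\ge 2$. In both regimes this is also the order of the cotype $2$ constant of $\mathcal S_p^n$.

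Behind these computations lie two general questions. How large can the volume ratio be when the cotype $2$ constant is given? How close to Euclidean are the large subspaces of such a space? The purpose of this paper is to answer them. Throughout, $c,C,C',\ldots$ are positive absolute constants whose values may change from line to line. Complex spaces are regarded as real ones.

\subsection{Volume ratio and cotype 2}
The (Rademacher) cotype $2$ constant $C_2(X)$ is the least $q$ such that
$$
\sum_i\|x_i\|^2\le q^2\,\E\Big\|\sum_i\varepsilon_ix_i\Big\|^2
$$
for all finite families $(x_i)$ in $X$, where the $\varepsilon_i$ are independent random signs. Replacing the signs by standard Gaussian variables defines the Gaussian cotype $2$ constant $C_2^g(X)$, which satisfies $1\le C_2^g(X)\le C_2(X)$. Since cotype passes to subspaces, it is natural to consider also
$$
\Lambda(X):=\sup\{\vr(Y): Y\neq\{0\}\text{ is a subspace of }X\}.
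$$
Bourgain and Milman \cite{BM} proved that $\vr(X)\le Cq\log^4(2q)$ whenever $C_2(X)\le q$. Milman and Pisier \cite{MP} improved this to
\begin{equation}\label{eq:BM}
\vr(X)\le Cq\log(2q).
\end{equation}
This is the form in which the estimate has been used ever since, see for instance \cite{GM,GPSTW,JKPP}. As far as we know, it has remained open whether the logarithm in \eqref{eq:BM} is needed. Our first result shows that exactly its square root is needed.

\begin{thm}\label{thm:vr}
For all $n\in\N$ and $q\ge1$,
\begin{align*}
c\min\big\{q\sqrt{\log(2q)},\sqrt n\big\}
&\le\sup\big\{\vr(X):\dim X=n,\ C_2(X)\le q\big\}\\
&\le C\min\big\{q\sqrt{\log(2q)},\sqrt n\big\}.
\end{align*}
Moreover, $\Lambda(X)\le Cq\sqrt{\log(2q)}$ holds under the weaker assumption $C_2^g(X)\le q$.
\end{thm}

For Gaussian cotype the cube shows that the upper bound cannot be improved. For Rademacher cotype it does not, because $C_2(\ell_\infty^n)=\sqrt n$. Our extremal body is instead the intersection of the cube with one rotated copy of itself. Its volume ratio still has order $\sqrt n$, but its cotype $2$ constant drops to the order $\sqrt{n/\log n}$.

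The upper bound uses a recent idea of Paouris and Pathak \cite{PP}, who compared the Gaussian measure with its restriction to a convex body in Bobkov's maximal Gaussian measure position \cite{Bo}. We apply their comparison in a constrained version of that position, in which the error term can be absorbed by the John ellipsoid. The estimate \eqref{eq:BM} is not used.

\subsection{Euclidean sections of every codimension}
Let $d_E$ denote the Banach--Mazur distance from $E$ to the Euclidean space of the same dimension. Szarek's argument produces in every $n$-dimensional space $X$ a subspace $E$ of codimension $k$ with $d_E\le(C\vr(X))^{n/k}$. For $X=\ell_1^n$, Garnaev and Gluskin \cite{GG} obtained the much stronger bound
\begin{equation}\label{eq:GG}
d_E\le C\sqrt{\frac nk\log\frac{\eee n}k}.
\end{equation}
For a general space with $C_2(X)\le q$, the best estimate we are aware of is
\begin{equation}\label{eq:PT}
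d_E\le Cq\sqrt{\frac nk}\,\log\frac{2qn}{k},
\end{equation}
which comes from the work of Milman and Pisier \cite{MP} and of Pajor and Tomczak-Jaegermann \cite{PT86}; see also \cite{GM}. Our second result says that \eqref{eq:GG} holds in every normed space, with a constant that is linear in $\Lambda(X)$.

\begin{thm}\label{thm:sections}
On every $n$-dimensional normed space $X$ there is a Euclidean norm $|\cdot|\ge\|\cdot\|$ with the following property. For each $1\le k<n$, a subspace $E$ of codimension $k$, chosen uniformly at random with respect to $|\cdot|$, satisfies with probability at least $1-\eee^{-k/10}$
$$
\|x\|\le|x|\le C\,\Lambda(X)\sqrt{\frac nk\log\frac{\eee n}k}\;\|x\|\qquad\text{for all }x\in E.
$$
In particular, if $C_2(X)\le q$, then
\begin{equation}\label{eq:cotypeGG}
d_E\le Cq\sqrt{\log(2q)}\,\sqrt{\frac nk\log\frac{\eee n}k}.
\end{equation}
\end{thm}

The Banach spaces on whose finite-dimensional subspaces $\Lambda$ is bounded are the spaces of weak cotype $2$ introduced in \cite{MP}. Hence the Garnaev--Gluskin estimate is valid throughout this class. For example, by \cite{TJ} it holds with an absolute constant in every $n$-dimensional subspace of $\mathcal S_p$, $1\le p\le2$. Applying Theorem~\ref{thm:sections} to $E$ and $E^\perp$ with $n=2k$ gives a Ka\v{s}in decomposition with constant $C\Lambda(X)$, where Szarek's argument gives $C\vr(X)^2$.

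Up to a constant, \eqref{eq:cotypeGG} is never worse than \eqref{eq:PT}. It is optimal in $q$ for $k=n/2$, and optimal in $n/k$ for bounded $q$, see Remark~\ref{rmk:optimal}. We do not claim optimality when both parameters are large at the same time.

\subsection{Organization of the paper}
Section~\ref{subsec:gauss} contains the constrained Gaussian position and Section~\ref{subsec:cubes} the extremal spaces. They are combined in Section~\ref{subsec:proof1} to give Theorem~\ref{thm:vr}. In Section~\ref{sec:sections} we build the Euclidean norm of Theorem~\ref{thm:sections} by alternating between the Gaussian position and a relative form of John's theorem.

\section{Proof of Theorem~\ref{thm:vr}}

We first fix the notation. In this section and the next, a \emph{body} is an origin-symmetric convex body and $L^\circ$ is the polar of $L$. We write $|\cdot|$ for the standard Euclidean norm, $B_2^N$ for its unit ball, and $P_F$ for the orthogonal projection onto $F$. The standard Gaussian measure is $\gamma$, and $g$ is a random vector with law $\gamma$, in the dimension given by the context. The measure $\gamma$ conditioned on $L$ is $\gamma_L$. For an $l$-dimensional body $D$ we put $\vrad(D)=(\vol_l(D)/\vol_l(B_2^l))^{1/l}$. The order on symmetric matrices is denoted by $\preceq$, and $\mathcal N(D,L)$ is the least number of translates of $L$ that cover $D$.

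We shall use Milman's ellipsoid \cite{Mi} in the regular form due to Pisier \cite[Chapter~7]{Pi}: for every body $L\subset\R^N$ there is a centered ellipsoid $\cE$ with
\begin{equation}\label{eq:M}
\vol_N(\cE)=\vol_N(L),\qquad \mathcal N(L,s\cE),\ \mathcal N(\cE,sL)\le \eee^{CN/s}\quad\text{for all }s\ge1.
\end{equation}
Among the translates of a body, the body itself has the largest section by a given linear subspace (Brunn) and the largest Gaussian measure (Anderson). Thus, for every $l$-dimensional subspace $F$,
\begin{equation}\label{eq:cover}
\vol_l(D\cap F)\le \mathcal N(D,L)\vol_l(L\cap F),\qquad\gamma(D)\le \mathcal N(D,L)\,\gamma(L).
\end{equation}
Since $\gamma(\sqrt N B_2^N)\ge1/2$, it follows that
\begin{equation}\label{eq:smallball}
\gamma(B^{-1}L)\ge C^{-N}\quad\text{for every invertible $B$ with }\sqrt N\,B(B_2^N)\subset\cE .
\end{equation}

Let $X=(\R^n,\|\cdot\|)$ have unit ball $K$. A \emph{Euclidean seminorm} is a function $a(x)=|vx|$, where $v:\R^n\to\R^N$ is linear. Its \emph{rank} is the rank of $v$. We say that $a$ has \emph{mass at most $m$} if there is a positive measure $\mu$ on $K^\circ$ such that $\mu(K^\circ)\le m$ and
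$$
a(x)^2\le\int_{K^\circ}\langle x,y\rangle^2\,\mu(\dint y)\qquad\text{for all }x\in\R^n.
$$
This is Pietsch's way of saying that the $2$-summing norm of $v$ is at most $\sqrt m$.

\begin{lemma}\label{lem:mass}
Let $|v\cdot|$ have mass at most $m$, and let $Y\subset X$ be an $l$-dimensional subspace on which $v$ is injective. Then $\vrad(v(K\cap Y))\le\vr(Y)\sqrt{m/l}$.
\end{lemma}

\begin{proof}
Write $\cE_Y=z(B_2^l)$ with $z:\R^l\to\R^n$ linear. Since $\cE_Y\subset K$, we have $|z^Ty|\le1$ for $y\in K^\circ$. Hence the squared Hilbert--Schmidt norm of $vz$ is at most $\int|z^Ty|^2\mu(\dint y)\le m$. The inequality between arithmetic and geometric means gives $\vrad(v\cE_Y)\le\sqrt{m/l}$. Finally, $\vrad(v(K\cap Y))=\vr(Y)\vrad(v\cE_Y)$.
\end{proof}

\subsection{A constrained Gaussian position}\label{subsec:gauss}
The next lemma is a version of the comparison theorem of Paouris and Pathak \cite{PP}. We give a complete proof, which follows their strategy but replaces stochastic localization by Caffarelli's contraction theorem. The last step is a standard comparison of martingales, used in this context by Eldan and Lehec \cite{EL}.

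\begin{lemma}\label{lem:compare}
Let $L\subset\R^N$ be a body with $\Cov(\gamma_L)\succeq\frac12I$. Then
$$
\E\dist(g,46tL)^2\le N\eee^{-2t^2}\qquad\text{for all }t\ge1,
$$
where $\dist$ is the Euclidean distance.
\end{lemma}

\begin{proof}
By Caffarelli's theorem \cite{Ca,FGP} there is a $1$-Lipschitz map $\varphi:\R^N\to L$ which is the gradient of a convex function and for which $\varphi(g)$ has law $\gamma_L$. Its Jacobian matrix $H$ exists almost everywhere, is symmetric, and satisfies $0\preceq H\preceq I$. The Gaussian Poincar\'e inequality gives
$$
\tfrac12I\preceq\Cov(\varphi(g))\preceq\E H(g)^2\preceq\E H(g).
$$
Let $(B_u)$ and $(B'_u)$ be independent standard Brownian motions in $\R^N$, with joint filtration $(\mathcal F_u)$. For $0\le u\le1/2$ put
$$
M_u=\E[\varphi(B_1)\,|\,\mathcal F_u],\qquad H_u=\E[H(B_1)\,|\,\mathcal F_u].
$$
Then $M_0=0$, $M_u\in L$ and $H_0\succeq\frac12I$. By It\^o's formula for the heat semigroup, $\dint M_u=H_u\,\dint B_u$ and $\dint H_u=\sum_iH_u^{(i)}\dint B_u^i$, where
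$$
H_u^{(i)}=\frac1{\sqrt{1-u}}\,\E\Big[H(B_1)\,\frac{B_1^i-B_u^i}{\sqrt{1-u}}\,\Big|\,\mathcal F_u\Big].
$$
The variables $(B_1^i-B_u^i)/\sqrt{1-u}$ are orthonormal given $\mathcal F_u$. So Bessel's inequality yields $\sum_i|H_u^{(i)}\theta|^2\le2|\theta|^2$ for all $\theta$, that is,
\begin{equation}\label{eq:bessel}
\sum_i(H_u^{(i)})^2\preceq2I .
\end{equation}

\medbreak
\paragraph{\it Counting small eigenvalues.} Let $s=1/(128t^2)$, $\beta=1/(8s)$ and $\psi(h)=\eee^{-\beta h}$. Let $A$ be a symmetric matrix with eigenvalues $h_j$. In an eigenbasis of $A$, the second derivative of $\tr\psi$ at $A$ in a symmetric direction $D$ equals
$$
\sum_{j,k}D_{jk}^2\,\frac{\psi'(h_j)-\psi'(h_k)}{h_j-h_k}\le\sum_{j,k}D_{jk}^2\,\frac{\psi''(h_j)+\psi''(h_k)}2=\beta^2\tr(D^2\eee^{-\beta A}).
$$
Here the quotient is read as $\psi''(h_j)$ if $h_j=h_k$, and the inequality holds because $\psi''$ is convex. Together with \eqref{eq:bessel}, It\^o's formula gives $\frac{\dint}{\dint u}\E\tr\eee^{-\beta H_u}\le\beta^2\,\E\tr\eee^{-\beta H_u}$, and therefore $\E\tr\eee^{-\beta H_u}\le N\eee^{\beta^2u-\beta/2}$. Let $\nu_u$ be the number of eigenvalues of $H_u$ below $1/4$. Then
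\begin{equation}\label{eq:count}
\E\nu_u\le N\eee^{\beta^2s-\beta/4}=N\eee^{-2t^2}\qquad\text{for }0\le u\le s.
\end{equation}

\medbreak
\paragraph{\it Extracting a Gaussian vector.} Let $U_u$ be obtained by applying the function $h\mapsto1/\max\{1,4h\}$ to $H_u$, and let $V_u=(I-U_u^2)^{1/2}$. Then $4H_uU_u=I-D_u$ with $D_u=(I-4H_u)_+$, and $\tr D_u^2\le\nu_u$. Define processes starting at $0$ by
$$
\dint W_u=U_u\,\dint B_u+V_u\,\dint B_u',\qquad\dint W'_u=V_u\,\dint B_u-U_u\,\dint B_u'.
$$
By L\'evy's characterization, $W$ and $W'$ are independent standard Brownian motions. Since $\dint B_u=U_u\,\dint W_u+V_u\,\dint W_u'$,
$$
4M_s=W_s-\int_0^sD_u\,\dint W_u+4\int_0^sH_uV_u\,\dint W_u'.
$$
The last integral is orthogonal to the constants and to all stochastic integrals against $W$. By the martingale representation theorem, its conditional expectation given $W$ vanishes. Consequently,
$$
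W_s=4\,\E[M_s\,|\,W]+\E\Big[\int_0^sD_u\,\dint W_u\,\Big|\,W\Big].
$$
The first term lies in $4L$. By \eqref{eq:count}, the second has mean square at most $sN\eee^{-2t^2}$. It remains to divide by $\sqrt s$ and to note that $4/\sqrt s\le46t$.
\end{proof}

Only a lower bound on the covariance is required in Lemma~\ref{lem:compare}. This allows us to add a one-sided constraint to the variational problem that defines the position.

\begin{proposition}\label{prop:position}
Let $L\subset\R^N$ be a body and $0<\lambda\le\infty$. The functional
$$
\Phi(A)=(\det A)^{1/2}\,\gamma(A^{-1}L)
$$
attains its maximum on the set of positive definite matrices with all eigenvalues at most $\lambda$. Every maximizer $A$ satisfies
\begin{equation}\label{eq:profile}
\E\dist(g,46t\,A^{-1}L)^2\le N\eee^{-2t^2}\qquad\text{for all }t\ge1.
\end{equation}
If $\lambda=\infty$, then in addition $\vol_{\dim F}(A^{-1}L\cap F)\le C^N$ for every subspace $F$.
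\end{proposition}

\begin{proof}
If $L\subset RB_2^N$ and $A$ has eigenvalues $\alpha_i$, then $\Phi(A)\le\prod_i\alpha_i^{1/2}\min\{1,R/\alpha_i\}$. This tends to $0$ as soon as one eigenvalue tends to $0$ or to $\infty$, so a maximizer exists. In terms of $P=A^{-2}$, the constraint reads $P\succeq\lambda^{-2}I$, and
$$
\Phi(A)=(2\pi)^{-N/2}(\det P)^{1/4}\int_L\eee^{-\langle Px,x\rangle/2}\,\dint x.
$$
The matrix $P+\delta\,\theta\theta^T$ is admissible for all $\theta\in\R^N$ and $\delta\ge0$. Differentiating $\log\Phi$ at $\delta=0$ gives
$$
\tfrac14|A\theta|^2-\tfrac12\,\E\langle\xi,A\theta\rangle^2\le0,\qquad\text{where $\xi$ has law }\gamma_{A^{-1}L}.
$$
Thus $\Cov(\gamma_{A^{-1}L})\succeq\frac12I$, and \eqref{eq:profile} follows from Lemma~\ref{lem:compare}.

Now let $\lambda=\infty$ and $L'=A^{-1}L$. Write the ellipsoid in \eqref{eq:M} as $\sqrt NB(B_2^N)$ with $B$ positive definite, and put $\tau=\det B/\det A$. Then $\vol_N(L')=\tau\vol_N(\sqrt NB_2^N)\le C^N\tau$. From $\Phi(A)\ge\Phi(B)$ and \eqref{eq:smallball} we get $\tau\le C^N\gamma(L')^2$. Hence $\vol_N(L')\le C^N\gamma(L')$. For $l=\dim F$, the inequality of Rogers and Shephard \cite{RS} states that
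$$
\vol_l(L'\cap F)\,\vol_{N-l}(P_{F^\perp}L')\le\binom Nl\vol_N(L').
$$
Since $\vol_{N-l}(P_{F^\perp}L')\ge\gamma(P_{F^\perp}L')\ge\gamma(L')$, the last assertion follows.
\end{proof}

\subsection{The intersection of two cubes}\label{subsec:cubes}
For $d\ge2$ let $H$ now denote the $d\times d$ Hartley matrix,
$$
H_{jk}=\frac1{\sqrt d}\Big(\cos\frac{2\pi jk}d+\sin\frac{2\pi jk}d\Big).
$$
It is symmetric, $H^2=I$, and $|H_{jk}|\le\sqrt{2/d}$. Let $X_d$ be $\R^d$ with the norm
$$
\|x\|=\max\{\|x\|_\infty,\|Hx\|_\infty\}.
$$
A Rademacher sum that exhibits the bad cotype of one of the two cubes is large in the norm of the other. We make this precise by a change of measure.

\begin{proposition}\label{prop:cubes}
We have $C_2(X_d)^2\le24d/\log d$.
\end{proposition}

\begin{proof}
Let $S=\sum_i\varepsilon_ix_i$ satisfy $\E\|S\|^2\le1$. Since $H$ is an isometry of $X_d$ and $\|x_i\|^2\le\|x_i\|_\infty^2+\|Hx_i\|_\infty^2$, it suffices to show that
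$$
\beta:=\frac1d\sum_i\|x_i\|_\infty^2\le\frac{12}{\log d}.
$$
We may assume that $\beta\ge1/\log d$. For each $i$ choose a coordinate $k(i)$ such that $a_i:=x_i(k(i))$ has modulus $\|x_i\|_\infty$, and put $b_k=\sum_{i:k(i)=k}a_i^2$. Then $b_k\le\E S(k)^2\le1$ and $\sum_kb_k=\beta d$. Let
$$
\lambda=\frac12\sqrt{\frac{\log d}\beta},\qquad D_j=\prod_i\big(1+\lambda a_iH_{jk(i)}\varepsilon_i\big),\qquad D=\frac1d\sum_{j=1}^dD_j.
$$
All factors are positive, because $|\lambda a_iH_{jk(i)}|\le\frac12\log d\cdot\sqrt{2/d}<1$.

\medbreak
\paragraph{\it First moment.} For each $j$ we have $\|S\|\ge(HS)(j)$. Using $H^TH=I$, we obtain
\begin{equation}\label{eq:first}
\E\big[D\|S\|\big]\ge\frac1d\sum_j\E\big[D_j\,(HS)(j)\big]
=\frac\lambda d\sum_ia_i\sum_jH_{jk(i)}(Hx_i)(j)=\lambda\beta.
\end{equation}

\medbreak
\paragraph{\it Second moment.} Let $\Gamma=H\,\mathrm{diag}(b_1,\ldots,b_d)\,H^T$. Then
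$$
\E[D_jD_l]=\prod_i\big(1+\lambda^2a_i^2H_{jk(i)}H_{lk(i)}\big)\le\exp(\lambda^2\Gamma_{jl}).
$$
We have $|\Gamma_{jl}|\le2\beta$, so that $\lambda^2|\Gamma_{jl}|\le\frac12\log d$. Also $\sum_{j,l}\Gamma_{jl}^2=\sum_kb_k^2\le\beta d$. The elementary inequality $\eee^z\le2+z^2\eee^{|z|}$ therefore gives
\begin{equation}\label{eq:second}
\E D^2\le2+\sqrt d\;\frac{\lambda^4\beta}d=2+\frac{\log^2d}{16\beta\sqrt d}\le2+\frac{\log^3d}{16\sqrt d}\le3.
\end{equation}

By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality, $\frac12\sqrt{\beta\log d}=\lambda\beta\le\sqrt3$. This is the required bound.
\end{proof}

Direct sums of these spaces give examples in which the dimension and the cotype constant can be prescribed separately.

\begin{proposition}\label{prop:sums}
For all integers $2\le d\le n$ there is an $n$-dimensional space $X_{n,d}$ with $C_2(X_{n,d})^2\le48d/\log d$, every nonzero subspace $Y$ of which satisfies
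$$
\vr(Y)\ge\frac{\dim Y}n\sqrt{\frac d{\pi\eee}}.
$$
\end{proposition}

\begin{proof}
Write $n=d_1+\ldots+d_r$ with $d\le d_i<2d$, so that $r\le n/d$. Let $X_{n,d}$ be the $\ell_2$-sum of $X_{d_1},\ldots,X_{d_r}$, and let $K$ be its unit ball. The cotype $2$ constant of an $\ell_2$-sum is the maximum of those of the summands, so the first claim follows from Proposition~\ref{prop:cubes}.

The map $(x_i)_{i\le r}\mapsto2^{-1/2}(x_i,Hx_i)_{i\le r}$ is a Euclidean isometry of $\R^n$ into $\R^{2n}$, and $K$ contains the preimage of the centered cube of side length $\sqrt{2/r}$. By Vaaler's theorem \cite{Va}, every central section of the cube of side length one has volume at least one. Hence $\vol_l(K\cap Y)\ge(2/r)^{l/2}$ for $l=\dim Y$. As $\vol_l(B_2^l)\le(2\pi\eee/l)^{l/2}$, we get $\vrad(K\cap Y)\ge\sqrt{l/(\pi\eee r)}$. The coordinate vectors belong to $K^\circ$, so $|\cdot|$ has mass at most $n$. Lemma~\ref{lem:mass} now yields $\vr(Y)\ge l/\sqrt{\pi\eee rn}$, which proves the second claim.
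\end{proof}

\subsection{Proof of Theorem~\ref{thm:vr}}\label{subsec:proof1}
We treat the two bounds separately.

\medbreak
\paragraph{\it Lower bound.} If $n=1$ or $q\le12$, a Euclidean space will do. Otherwise let $d$ be the largest integer in $[2,n]$ with $48d/\log d\le q^2$; note that $2$ is such an integer. If $d<n$, then $d+1>q^2\log(d+1)/48$. In particular $d+1\ge\max\{3,q^2/48\}$, and inserting this in the logarithm gives $d\ge cq^2\log(2q)$. In all cases $d\ge c\min\{q^2\log(2q),n\}$. By Proposition~\ref{prop:sums}, $C_2(X_{n,d})\le q$ and $\vr(X_{n,d})\ge c\sqrt d$.

\medbreak
\paragraph{\it Upper bound.} John's theorem gives $\vr(X)\le\sqrt n$, so only the last assertion of the theorem needs proof. Let $C_2^g(X)\le q$ and $\Lambda=\Lambda(X)$, and choose coordinates in which $\cE_X=B_2^n$. By John's theorem there are unit vectors $u_j\in K^\circ$ and weights $c_j>0$ with
$$
\sum_jc_ju_ju_j^T=I,\qquad\sum_jc_j=n.
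$$
In particular, $|\cdot|$ has mass at most $n$. Let $A$ be a maximizer in Proposition~\ref{prop:position} for $L=K$ and $\lambda=\Lambda/\sqrt n$. We shall estimate $\det A$ from above and from below.

Put $t=\sqrt{\log(\eee\Lambda)}$. Since $\|Az\|\le|Az|\le\lambda|z|$ for all $z$, it follows from \eqref{eq:profile} that
$$
(\E\|Ag\|^2)^{1/2}\le46t+\lambda\sqrt n\,\eee^{-t^2}\le47t.
$$
The vector $g$ has the same law as $\sum_j\sqrt{c_j}\,g_ju_j$, where the $g_j$ are independent standard Gaussian variables. The cotype inequality therefore gives
\begin{equation}\label{eq:detupper}
n(\det A)^{1/n}\le\tr A=\sum_jc_j\langle Au_j,u_j\rangle\le\sqrt n\Big(\sum_jc_j\|Au_j\|^2\Big)^{1/2}\le47qt\sqrt n.
\end{equation}

Next, let $\cE$ be the ellipsoid from \eqref{eq:M} for $K$, with semi-axes $\sigma_1,\ldots,\sigma_n$. Then $\vr(X)^n=\prod_i\sigma_i$. Let $B$ be the positive definite matrix with the same axes and with eigenvalues $\min\{\sigma_i,\Lambda\}/\sqrt n$. It is admissible in Proposition~\ref{prop:position}, and $\sqrt nB(B_2^n)\subset\cE$. By \eqref{eq:smallball},
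$$
\det A\ge\Phi(A)^2\ge\Phi(B)^2\ge C^{-n}\det B.
$$
In combination with \eqref{eq:detupper}, this shows that
\begin{equation}\label{eq:short}
\prod_{i=1}^n\min\{\sigma_i,\Lambda\}\le(Cqt)^n.
\end{equation}
Let $F$ be the span of the axes with $\sigma_i>\Lambda$, and let $l=\dim F$. If $l\ge1$, then \eqref{eq:M}, \eqref{eq:cover} and Lemma~\ref{lem:mass} give
\begin{equation}\label{eq:long}
\prod_{i:\sigma_i>\Lambda}\frac{\sigma_i}\Lambda=\frac{\vrad(\cE\cap F)^l}{\Lambda^l}\le C^n\,\frac{\vrad(K\cap F)^l}{\Lambda^l}\le C^n\Big(\frac nl\Big)^{l/2}\le(C\eee)^n.
\end{equation}
Multiplying \eqref{eq:short} and \eqref{eq:long}, we arrive at $\vr(X)\le Cq\sqrt{\log(\eee\Lambda(X))}$.

This inequality applies to every subspace $Y$ of $X$, and $C_2^g(Y)\le q$, $\Lambda(Y)\le\Lambda$. Taking the supremum over $Y$ yields
$$
\Lambda\le Cq\sqrt{\log(\eee\Lambda)}.
$$
As $\log(\eee\Lambda)\le\Lambda$, we first get $\Lambda\le C^2q^2$ and then $\Lambda\le C'q\sqrt{\log(2q)}$. \hfill$\Box$

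\section{Proof of Theorem~\ref{thm:sections}}\label{sec:sections}

In this section $X=(\R^n,\|\cdot\|)$ is fixed, $K$ is its unit ball, and $\Lambda=\Lambda(X)$. We call a Euclidean seminorm $h=|v\cdot|$ \emph{$\rho$-regular} if
\begin{equation}\label{eq:regular}
\E\dist\big(g,\rho t\,(vK)^\circ\big)^2\le n\,\eee^{-2t^2}\qquad\text{for all }t\ge1.
\end{equation}
The distance depends only on the projection of $g$ onto the range of $v$. So the definition does not depend on the choice of the map $v$ that represents $h$. If $h$ is $\rho$-regular and $\kappa>0$, then $\kappa h$ is $\kappa\rho$-regular. Our aim is to find a $C\Lambda\sqrt n$-regular Euclidean norm that dominates $\|\cdot\|$. It will be assembled from pieces by means of the following observation.

\begin{lemma}\label{lem:sum}
If $h_j$ is $\rho_j$-regular for $j=1,\ldots,J$, then $(\sum_jh_j^2)^{1/2}$ is $\rho$-regular with $\rho=\sum_j(j+1)\rho_j$.
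\end{lemma}

\begin{proof}
Let $h_j=|v_j\cdot|$ and $v=(v_1,\ldots,v_J)$. The product of the sets $\rho_j(j+1)t\,(v_jK)^\circ$ is contained in $\rho t\,(vK)^\circ$. The mean square distance from $g$ to this product is at most $n\sum_{j\ge1}\eee^{-2(j+1)^2t^2}\le n\,\eee^{-2t^2}$.
\end{proof}

\subsection{From sections to projections}
Lemma~\ref{lem:mass} controls the volume of sections of $K$, whereas we need to control projections. Comparisons of this kind go back to Pajor and Tomczak-Jaegermann \cite{PT89}, see also \cite[Chapter~9]{Pi}. What matters here is that the loss depends only on the relative dimension. The proof uses Lewis' argument \cite{Le} and Pisier's estimate of the $K$-convexity constant \cite[Chapter~2]{Pi}. The latter states that for every finite-dimensional space $Z$ and every $\xi\in L_2(\R^l,\gamma;Z)$,
\begin{equation}\label{eq:Kconvex}
\Big(\E\Big\|\sum_{i=1}^lg_i\,\E[g_i\xi(g)]\Big\|_Z^2\Big)^{1/2}\le C\log(\eee\, d_Z)\,\big(\E\|\xi(g)\|_Z^2\big)^{1/2}.
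\end{equation}
We also use that every body $D\subset\R^l$ satisfies
\begin{equation}\label{eq:urysohn}
\frac{c\sqrt l}{\E\|g\|_D}\le\vrad(D)\le\frac C{\sqrt l}\,\E\max_{x\in D}\langle g,x\rangle,
\end{equation}
by integration in polar coordinates and Urysohn's inequality \cite[Chapter~1]{Pi}.

\begin{lemma}\label{lem:projection}
Let $v:\R^n\to\R^l$ be surjective and let $|v\cdot|$ have mass at most $m$. Then
$$
\vrad(vK)\le C\Lambda\sqrt{\frac ml}\,\log\frac{\eee n}l.
$$
\end{lemma}

\begin{proof}
Let $\cE$ be the ellipsoid from \eqref{eq:M} for $K$, let $s=n/l$, and put
$$
K_1=(K\cap s\cE)+s^{-1}\cE.
$$
By \eqref{eq:M}, $K$ is covered by $\eee^{Cl}$ translates of $2(K\cap s\cE)\subset2K_1$, and $K_1$ is covered by $\eee^{Cl}$ translates of $2K$. In view of \eqref{eq:cover},
\begin{equation}\label{eq:K1}
\vol_l(vK)\le C^l\vol_l(vK_1),\qquad\vol_l(K_1\cap Y)\le C^l\vol_l(K\cap Y)
\end{equation}
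for every $l$-dimensional subspace $Y$. Since $s^{-1}\cE\subset K_1\subset2s\cE$, the factor in \eqref{eq:Kconvex} for the space with unit ball $K_1$ is at most $\kappa:=C\log(\eee n/l)$.

For a linear map $u:\R^l\to\R^n$ write $\ell(u)=(\E\|ug\|_{K_1}^2)^{1/2}$. Choose $u$ to maximize $\delta:=|\det(vu)|^{1/l}$ subject to $\ell(u)\le1$, and put $w=(vu)^{-1}v$. For every $u'$ and $\tau>0$, maximality gives $|\det(I+\tau wu')|\le(1+\tau\ell(u'))^l$. Letting $\tau\to0$, we obtain $\tr(wu')\le l\cdot\ell(u')$.

Let $\xi(g)\in K_1$ be a measurable choice of a maximizer of $x\mapsto\langle g,wx\rangle$ on $K_1$, and let $u'=\E[\xi(g)g^T]$. Then $\ell(u')\le\kappa$ by \eqref{eq:Kconvex}, and so
$$
\E\max_{x\in K_1}\langle g,wx\rangle=\tr(wu')\le\kappa l.
$$
The upper estimate in \eqref{eq:urysohn} gives $\vrad(vK_1)=\delta\vrad(wK_1)\le C\kappa\delta\sqrt l$. Now let $Y=u(\R^l)$ and $D=u^{-1}(K_1)$. Then $\E\|g\|_D\le1$, and the lower estimate in \eqref{eq:urysohn} gives $\vrad(v(K_1\cap Y))=\delta\vrad(D)\ge c\,\delta\sqrt l$. With \eqref{eq:K1} we conclude that $\vrad(vK)\le C\kappa\vrad(v(K\cap Y))$, and Lemma~\ref{lem:mass} finishes the proof.
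\end{proof}

\subsection{From small mass to small codimension}
We show next that a seminorm of small mass is dominated by a regular one on a subspace of small codimension.

\begin{proposition}\label{prop:dominate}
Let $a$ be a Euclidean seminorm of mass at most $m$, where $m>0$, and let $J\in\N$. There are a $CJ^3\Lambda\sqrt m$-regular Euclidean seminorm $h$ and a subspace $E$ of codimension at most $2^{-J}n$ such that $a\le h$ on $E$.
\end{proposition}

\begin{proof}
Suppose that $a$ has rank $N>2^{-J}n$. We claim that
\begin{equation}\label{eq:halving}
a^2\le h_1^2+a_1^2,
\end{equation}
where $h_1$ is $CJ\Lambda\sqrt m$-regular, and $a_1\le a$ is a Euclidean seminorm of rank at most $N/2$.

Write $a=|v\cdot|$ with $v:\R^n\to\R^N$ surjective. Let $A$ be a maximizer in Proposition~\ref{prop:position} for $L=(vK)^\circ$ and $\lambda=\infty$. As $A^{-1}L=(AvK)^\circ$, the seminorm $|Av\cdot|$ is $46$-regular. Let $\alpha_1\le\ldots\le\alpha_N$ be the eigenvalues of $A$, with orthonormal eigenvectors $z_1,\ldots,z_N$. Put $l=\lfloor N/2\rfloor+1$ and $F=\mathrm{span}\{z_1,\ldots,z_l\}$.

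Since $l>N/2$, the last part of Proposition~\ref{prop:position} gives $\vrad(A^{-1}L\cap F)\le C\sqrt l$. The polar of this section within $F$ is $P_FAvK=AP_FvK$. The reverse Santal\'o inequality \cite{BM} states that $\vrad(D)\vrad(D^\circ)\ge c$ for every body $D$. Together with Lemma~\ref{lem:projection}, applied to $P_Fv$, it yields
$$
\frac c{\sqrt l}\le\vrad(AP_FvK)\le\alpha_l\vrad(P_FvK)\le C\alpha_l\,\Lambda\sqrt{\frac ml}\,\log\frac{\eee n}l .
$$
Because $l>2^{-J-1}n$, it follows that $\alpha_l^{-1}\le CJ\Lambda\sqrt m$. With $F'=\mathrm{span}\{z_1,\ldots,z_{l-1}\}$ we have $|y|^2\le\alpha_l^{-2}|Ay|^2+|P_{F'}y|^2$ for all $y\in\R^N$. Thus \eqref{eq:halving} holds with $h_1=\alpha_l^{-1}|Av\cdot|$ and $a_1=|P_{F'}v\cdot|$.

The seminorm $a_1$ again has mass at most $m$, so the step can be repeated. After $r\le J$ steps we reach $a^2\le h_1^2+\ldots+h_r^2+a_r^2$, where $a_r$ has rank at most $2^{-J}n$. (If the rank of $a$ is already that small, then $r=0$ and $a_0=a$.) Take $E=\{a_r=0\}$ and $h=(h_1^2+\ldots+h_r^2)^{1/2}$, and apply Lemma~\ref{lem:sum}.
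\end{proof}

\subsection{From small codimension to small mass}
The following relative form of John's theorem goes in the opposite direction. Its proof adapts the determinant maximization argument of Kiefer and Wolfowitz \cite{KW}.

\begin{proposition}\label{prop:john}
Let $f$ be a Euclidean seminorm such that $\|x\|\le f(x)$ on a subspace $E$ of codimension $k$, and let $0<\eta\le1$. There is a Euclidean seminorm $a$ of mass at most $2k/\eta$ such that
$$
\|x\|^2\le(1+\eta)f(x)^2+a(x)^2\qquad\text{for all }x\in\R^n.
$$
\end{proposition}

\begin{proof}
Write $f(x)^2=\langle Qx,x\rangle$ with $Q\succeq0$. For a finite positive measure $\mu$ on $K^\circ$ put $S_\mu=\int yy^T\mu(\dint y)$, and consider
$$
\log\det\big((1+\eta)Q+S_\mu\big)-\mu(K^\circ).
$$
This functional is weakly upper semicontinuous, is not identically $-\infty$, and tends to $-\infty$ as $\mu(K^\circ)\to\infty$. So it has a maximizer $\mu$. Let $m=\mu(K^\circ)$ and $R=(1+\eta)Q+S_\mu$, which is positive definite. Adding a small point mass to $\mu$, and rescaling $\mu$, give the two conditions
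$$
\langle R^{-1}y,y\rangle\le1\quad\text{for all }y\in K^\circ,\qquad\quad\int\langle R^{-1}y,y\rangle\,\mu(\dint y)=m.
$$
The first implies $\|x\|^2\le\langle Rx,x\rangle$, which is the required inequality with $a(x)^2=\langle S_\mu x,x\rangle$.

It remains to bound $m$. Let $z_1,\ldots,z_n$ be an orthonormal basis for the scalar product $\langle R\,\cdot,\cdot\rangle$ such that $z_{k+1},\ldots,z_n$ span $E$. Then $\langle R^{-1}y,y\rangle=\sum_i\langle y,z_i\rangle^2$. On $E$ we have $(1+\eta)\|x\|^2\le\langle Rx,x\rangle$, so that for $y\in K^\circ$,
$$
\sum_{i>k}\langle y,z_i\rangle^2=\max\{\langle y,x\rangle^2:x\in E,\ \langle Rx,x\rangle\le1\}\le\frac1{1+\eta}.
$$
For $i\le k$ we use $\int\langle y,z_i\rangle^2\mu(\dint y)=\langle S_\mu z_i,z_i\rangle\le1$. The second condition now gives $m\le k+m/(1+\eta)$, that is, $m\le k(1+\eta)/\eta\le2k/\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sections}}
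We alternate between the last two propositions and then pass to random subspaces.

\medbreak
\paragraph{\it Construction of the Euclidean norm.} We define Euclidean seminorms $f_j$ and subspaces $E_j$ such that
\begin{equation}\label{eq:invariant}
\|x\|\le f_j(x)\quad\text{on }E_j,\qquad\operatorname{codim}E_j\le8^{-j}n.
\end{equation}
Start with $f_0=0$ and $E_0=\{0\}$. Let $j\ge1$ and $\eta_j=2^{1-j}$. Proposition~\ref{prop:john}, applied to $f_{j-1}$ and $E_{j-1}$, provides a seminorm $a_j$ of mass at most $8\cdot4^{-j}n$ with
$$
\|x\|^2\le(1+\eta_j)f_{j-1}(x)^2+a_j(x)^2\qquad\text{for all }x\in\R^n.
$$
Proposition~\ref{prop:dominate} with $J=3j$ then provides a $C2^{-j}j^3\Lambda\sqrt n$-regular seminorm $h_j$ such that $a_j\le h_j$ on a subspace $E_j$ of codimension at most $8^{-j}n$. Hence \eqref{eq:invariant} holds with $f_j^2=(1+\eta_j)f_{j-1}^2+h_j^2$.

We stop at the first index $r$ with $8^{-r}n<1$, for which $E_r=\R^n$. Since $\prod_j(1+\eta_j)\le\eee^2<9$,
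$$
\|x\|\le f_r(x)\le h(x):=3\Big(\sum_{j=1}^rh_j(x)^2\Big)^{1/2}\qquad\text{for all }x\in\R^n.
$$
The series $\sum_j(j+1)j^32^{-j}$ converges. By Lemma~\ref{lem:sum}, the Euclidean norm $h$ is therefore $\rho$-regular with $\rho=C\Lambda\sqrt n$. We change coordinates so that $h=|\cdot|$. Then $\|\cdot\|\le|\cdot|$, and \eqref{eq:regular} holds with $v$ equal to the identity.

\medbreak
\paragraph{\it Random subspaces.} Fix $1\le k<n$ and put
$$
t=\sqrt{\log\big(8\sqrt{n/k}\big)},\qquad R=\frac{8\rho t}{\sqrt k},\qquad\Omega=\{x\in\R^n:|x|=1,\ \|x\|\le1/R\}.
$$
Note that $t\ge1$ and $R\le C\Lambda\sqrt{(n/k)\log(\eee n/k)}$. A subspace $E$ that misses $\Omega$ satisfies $|x|\le R\|x\|$ for all $x\in E$. So we may assume that $\Omega\ne\varnothing$, and we have to bound the probability that $E$ meets $\Omega$. Splitting $g$ into its nearest point in $\rho tK^\circ$ and a remainder, we see from \eqref{eq:regular} that
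$$
\E\max_{x\in\Omega}\langle g,x\rangle\le\frac{\rho t}R+\sqrt n\,\eee^{-t^2}=\frac{\sqrt k}4.
$$
Realize $E$ as the kernel of a $k\times n$ matrix $G$ with independent standard Gaussian entries, and let $g'$ be a standard Gaussian vector in $\R^k$. Gordon's inequality \cite{Go} states that
$$
\E\min_{x\in\Omega}|Gx|\ge\E|g'|-\E\max_{x\in\Omega}\langle g,x\rangle.
$$
Since $\E|g'|\ge\sqrt{k/2}$, the right-hand side is at least $\sqrt{k/5}$. The minimum is a $1$-Lipschitz function of $G$, so by Gaussian concentration it vanishes with probability at most $\eee^{-k/10}$. This proves the first part of the theorem, and \eqref{eq:cotypeGG} follows from Theorem~\ref{thm:vr}. \hfill$\Box$

\begin{rmk}\label{rmk:optimal}
Neither factor in \eqref{eq:cotypeGG} can be improved, apart from the trivial bound $d_E\le\sqrt n$.

For the dependence on $q$, take the space $X_{n,d}$ used in Section~\ref{subsec:proof1}. By Proposition~\ref{prop:sums}, each of its subspaces $E$ of dimension at least $n/2$ has $d_E\ge\vr(E)\ge c\min\{q\sqrt{\log(2q)},\sqrt n\}$.

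For the dependence on $n/k$, the usual packing argument shows that every subspace $E\subset\ell_1^n$ of codimension $k$ has $d_E\ge c\min\{\sqrt{(n/k)\log(\eee n/k)},\sqrt n\}$. Indeed, we may assume $n/k\ge\eee^{16}$. Put $s=\lceil8k/\log(n/k)\rceil\le k$, and let $T$ be any set of at least $n/2$ coordinates. By \cite[Lemma~10.12]{FR}, $T$ has at least $(n/(8s))^{s/2}>5^k$ subsets of size $s$ whose pairwise intersections have size less than $s/2$. The normed space $\ell_1^T/(E\cap\ell_1^T)$ has dimension at most $k$. By comparing volumes, two of the vectors $s^{-1}\mathbf 1_S$ associated with these subsets are within distance $1/2$ in this space. Hence there is $x\in E$ with $\|x\|_1\le5/2$ whose restriction to at most $2s$ coordinates of $T$ has norm at least $1/2$. Removing these coordinates and repeating, we obtain $r=\lfloor n/(4s)\rfloor$ such vectors $x_i$ with disjoint sets of coordinates. Then $r/2\le\E\|\sum_i\varepsilon_ix_i\|_1\le\frac52d_E\sqrt r$, which gives the claim.
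\end{rmk}

\begin{thebibliography}{99}

\bibitem{Bo} S.~G.~Bobkov, On Milman's ellipsoids and $M$-position of convex bodies, in: \emph{Concentration, Functional Inequalities and Isoperimetry}, Contemp. Math. 545, Amer. Math. Soc., 2011, 23--33.

\bibitem{BM} J.~Bourgain and V.~D.~Milman, New volume ratio properties for convex symmetric bodies in $\R^n$, \emph{Invent. Math.} 88 (1987), 319--340.

\bibitem{Ca} L.~A.~Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000), 547--563.

\bibitem{EL} R.~Eldan and J.~Lehec, Bounding the norm of a log-concave vector via thin-shell estimates, in: \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014, 107--122.

\bibitem{FGP} M.~Fathi, N.~Gozlan and M.~Prod'homme, A proof of the Caffarelli contraction theorem via entropic regularization, \emph{Calc. Var. Partial Differential Equations} 59 (2020), Paper No.~96.

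\bibitem{FR} S.~Foucart and H.~Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}, Birkh\"auser, 2013.

\bibitem{GG} A.~Yu.~Garnaev and E.~D.~Gluskin, The widths of a Euclidean ball, \emph{Dokl. Akad. Nauk SSSR} 277 (1984), 1048--1052.

\bibitem{GM} A.~A.~Giannopoulos and V.~D.~Milman, Low $M^*$-estimates on coordinate subspaces, \emph{J. Funct. Anal.} 147 (1997), 457--484.

\bibitem{GPSTW} O.~Giladi, J.~Prochno, C.~Sch\"utt, N.~Tomczak-Jaegermann and E.~Werner, On the geometry of projective tensor products, \emph{J. Funct. Anal.} 273 (2017), 471--495.

\bibitem{Go} Y.~Gordon, On Milman's inequality and random subspaces which escape through a mesh in $\R^n$, in: \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, Springer, 1988, 84--106.

\bibitem{JKPP} M.~Junge, A.~M.~Kubicki, C.~Palazuelos and D.~P\'erez-Garc\'ia, Geometry of Banach spaces: a new route towards position based cryptography, arXiv:2103.16357.

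\bibitem{KPT} Z.~Kabluchko, J.~Prochno and C.~Th\"ale, Exact asymptotic volume and volume ratio of Schatten unit balls, \emph{J. Approx. Theory} 257 (2020), 105457.

\bibitem{Ka} B.~S.~Ka\v{s}in, The widths of certain finite-dimensional sets and classes of smooth functions, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41 (1977), 334--351.

\bibitem{KW} J.~Kiefer and J.~Wolfowitz, The equivalence of two extremum problems, \emph{Canad. J. Math.} 12 (1960), 363--366.

\bibitem{Le} D.~R.~Lewis, Ellipsoids defined by Banach ideal norms, \emph{Mathematika} 26 (1979), 18--29.

\bibitem{Mi} V.~D.~Milman, In\'egalit\'e de Brunn--Minkowski inverse et applications \`a la th\'eorie locale des espaces norm\'es, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 302 (1986), 25--28.

\bibitem{MP} V.~D.~Milman and G.~Pisier, Banach spaces with a weak cotype $2$ property, \emph{Israel J. Math.} 54 (1986), 139--158.

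\bibitem{PT86} A.~Pajor and N.~Tomczak-Jaegermann, Subspaces of small codimension of finite-dimensional Banach spaces, \emph{Proc. Amer. Math. Soc.} 97 (1986), 637--642.

\bibitem{PT89} A.~Pajor and N.~Tomczak-Jaegermann, Volume ratio and other $s$-numbers of operators related to local properties of Banach spaces, \emph{J. Funct. Anal.} 87 (1989), 273--293.

\bibitem{PP} G.~Paouris and R.~Pathak, Optimal mean width and metric entropy estimates for convex bodies, arXiv:2607.29522 (2026).

\bibitem{Pi} G.~Pisier, \emph{The Volume of Convex Bodies and Banach Space Geometry}, Cambridge Tracts in Math. 94, Cambridge University Press, 1989.

\bibitem{RS} C.~A.~Rogers and G.~C.~Shephard, Convex bodies associated with a given convex body, \emph{J. London Math. Soc.} 33 (1958), 270--281.

\bibitem{SR} J.~Saint Raymond, Le volume des id\'eaux d'op\'erateurs classiques, \emph{Studia Math.} 80 (1984), 63--75.

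\bibitem{Sz} S.~J.~Szarek, On Kashin's almost Euclidean orthogonal decomposition of $\ell^1_n$, \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 26 (1978), 691--694.

\bibitem{ST} S.~J.~Szarek and N.~Tomczak-Jaegermann, On nearly Euclidean decomposition for some classes of Banach spaces, \emph{Compositio Math.} 40 (1980), 367--385.

\bibitem{TJ} N.~Tomczak-Jaegermann, The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$ $(1\le p<\infty)$, \emph{Studia Math.} 50 (1974), 163--182.

\bibitem{Va} J.~D.~Vaaler, A geometric inequality with applications to linear forms, \emph{Pacific J. Math.} 83 (1979), 543--553.

\end{thebibliography}

\end{document}
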